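\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\keywords{Hurwitz zeta function, sixth moment, exponential sums, asymptotic expansions, polylogarithm}
\subjclass[2020]{11M35, 11L07, 41A60, 60F05}

\begin{document}

\title[The moments of the Hurwitz zeta function]{The moments of the Hurwitz zeta function\\ up to the sixth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the moments of the Hurwitz zeta function $\zeta(s,a)$ on the critical line beyond the fourth. For almost every $a>0$ and every real $0<k<3$, we prove that the $2k$th moment is asymptotic to $\Gamma(k+1)T(\log T)^k$, in accordance with the Gaussian conjecture of Heap and Sahay. For the sixth moment, we establish the predicted formula $6T(\log T)^3$ in the mean over $a$ and, for almost every $a$, for all $T$ outside a set whose logarithmic measure up to $X$ is $O((\log\log X)^{15})$. The underlying estimate is uniform for large $a$, and it gives the mean size of the remainder of the large-$a$ asymptotic expansion when $|s|$ is much larger than $a$.
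\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec1}

The subject of this paper is the size, on the critical line $s=\frac12+it$, of the Hurwitz zeta function. For $a>0$, this function is the analytic continuation to $s\neq1$ of the series
\[
\zeta(s,a)=\sum_{n=0}^\infty\frac1{(n+a)^s},\qquad \Re(s)>1.
\]
When $a$ is large compared with $|s|$, it is described by the asymptotic expansion
\begin{equation}\label{expansion}
\zeta(s,a)=\frac12a^{-s}+\frac{a^{1-s}}{s-1}+a^{1-s}\left(\sum_{n=1}^{N-1}\frac{B_{2n}}{(2n)!}\frac{(s)_{2n-1}}{a^{2n}}+R_N(s,a)\right),
\end{equation}
for whose remainder Nemes \cite{Nemes} gave realistic bounds. As he points out, the expansion is useful only if $s=o(a)$. For $t$ much larger than $a$, the function oscillates irregularly, and its size is traditionally measured by the moments
\[
M_k(T,a)=\int_0^T\left|\zeta\left(\tfrac12+it,a\right)\right|^{2k}dt .
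\]

Rane \cite{Rane} showed that $M_1(T,a)\sim T\log T$ for every $a$. The mean square with respect to $a$ was studied by Koksma and Lekkerkerker \cite{KL}, Andersson \cite{Andersson}, and Katsurada and Matsumoto \cite{KM}. The higher moments depend on the arithmetic nature of $a$. For rational $a$ the expected order is $T(\log T)^{k^2}$, as for the Riemann zeta function (see Sahay \cite{Sahay}). For $a$ of irrationality exponent less than $3$, Heap and Sahay \cite{HS} proved that $M_2(T,a)\ll T(\log T)^2$, and they deduced the order of magnitude of $M_k(T,a)$ for $0\le k\le2$. They conjectured that, for typical irrational $a$, the values on the critical line have a complex Gaussian distribution. In terms of moments, the prediction is that
\begin{equation}\label{HSconj}
M_k(T,a)\sim\Gamma(k+1)\,T(\log T)^k
\end{equation}
as $T\to\infty$, for almost every $a$. We are not aware of any asymptotic formula for $M_k(T,a)$ with $k>2$ in the literature, either for fixed $a$ or on average over $a$. For the Riemann zeta function, even the bound $M_3(T,1)\ll T^{1+\varepsilon}$ is open; see de Faveri and Pandey \cite{FP} for recent progress.

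Our aim is to establish \eqref{HSconj} up to the sixth moment. The first theorem covers all the smaller exponents.

\begin{theorem}\label{thm1}
For almost every $a>0$, the formula \eqref{HSconj} holds for every real $k$ with $0<k<3$.
\end{theorem}

The second theorem concerns the sixth moment itself.

\begin{theorem}\label{thm2}
As $T\to\infty$,
\begin{equation}\label{L1}
\int_1^2\left|M_3(T,a)-6T(\log T)^3\right|da\ll T(\log T)^{3-\frac1{62}} .
\end{equation}
Moreover, almost every $a>0$ has the following three properties.
\begin{enumerate}
\item[(i)] There is a set $\mathcal E_a\subset[1,\infty)$ such that
\[
M_3(T,a)\sim6T(\log T)^3\quad(T\to\infty,\ T\notin\mathcal E_a),\qquad\int_{\mathcal E_a\cap[1,X]}\frac{dT}T\ll_a(\log\log X)^{15}\quad(X\to\infty).
\]
\item[(ii)] As $T\to\infty$ without restriction,
\[
6+o(1)\le\frac{M_3(T,a)}{T(\log T)^3}\ll_a(\log\log T)^{15}.
\]
\item[(iii)] As $T\to\infty$ without restriction,
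\[
\int_1^T\left|\zeta\left(\tfrac12+it,a\right)\right|^6\frac{dt}t\sim\frac32(\log T)^4 .
\]
\end{enumerate}
\end{theorem}

The set $\mathcal E_a$ is very thin, since the whole of $[1,X]$ has logarithmic measure $\log X$. We have not been able to remove it, so \eqref{HSconj} for $k=3$ and unrestricted $T$ remains open. The obstacle is described in Section \ref{sec6}.

Both theorems follow from a mean value estimate which is uniform in the size of $a$. We write $x_+=\max(x,0)$.

\begin{theorem}\label{thm3}
Let $2<k\le3$. Put $\kappa=k-1$ if $k<3$, and $\kappa=1$ if $k=3$. If $A\ge1$, $T\ge16A$, $\LL=\log(T/A)$ and $0<\varepsilon\le1$, then
\[
\int_A^{A+1}\left(\left|\frac1{T\LL^k}\int_T^{2T}\left|\zeta\left(\tfrac12+it,a\right)\right|^{2k}dt-\Gamma(k+1)\right|-\varepsilon\right)_{\!+}da\ll_k\frac{(\log\LL)^{12}}{\varepsilon^{60}\LL^{\kappa}} .
\]
\end{theorem}

To state the main analytic tool, we need some notation. We put $e(x)=e^{2\pi ix}$. For a finite interval $I$ of positive integers, with $|I|$ elements, we define
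\[
S_I=\sum_{n\in I}n^{it}e(n\alpha),\qquad X_I=\sum_{n\in I}n^{-\frac12+it}e(n\alpha).
\]
For a function $f(t,\alpha)$ of period $1$ in $\alpha$, we write
\[
\E_tf=\frac1T\int_T^{2T}f\,dt,\qquad\E f=\int_0^1\E_tf\,d\alpha,\qquad\|f\|_p=(\E|f|^p)^{1/p}.
\]
From now on, implied constants may depend on $k$ or $p$, but on nothing else unless this is indicated.

\begin{theorem}\label{thm4}
Let $4<p\le6$, $T>0$, $K\ge1$ and $L\ge L_0=\max(1,K^2/T)$. If $I\subset[K,2K]$ and $|I|\le L$, then
\[
\E|S_I|^p\ll L^{p/2}\left(1+(L_0/L)^{3-p/2}\log2K\right).
\]
\end{theorem}

The proof of Theorem \ref{thm4} is a one-step version of the high--low method of Guth, Maldague and Wang \cite{GMW} (see also \cite{FGM}), combined with the bilinear decomposition of Tao, Vargas and Vega \cite{TVV}. For sums along the parabola, the sharp logarithmic loss in $L^6$ has been obtained recently; see Li and Yung \cite{LY} and the references therein. We give a direct argument because we need $K$ as large as $T$. For $K$ much larger than $T^{1/2}$, the bound is false for general coefficients and depends on the exclusion of small $t$.

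To pass from Theorem \ref{thm4} to Theorem \ref{thm3}, we regard $\zeta(s,a)$ as a Fourier series in $a$. Widely separated blocks of this series behave like martingale differences, as in the work of Salem and Zygmund \cite{SZ} on lacunary series. We apply Lindeberg's replacement method to the $t$-average, and we control its fluctuations in $a$ by an exponential test function, in the spirit of Freedman's inequality \cite{Freedman}.

The paper is organised as follows. Section \ref{sec2} contains the proof of Theorem \ref{thm4}, and Section \ref{sec3} that of Theorem \ref{thm3}. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec4}. In Section \ref{sec5}, we apply the results to the remainder in \eqref{expansion} and to the polylogarithm. Section \ref{sec6} discusses the limits of the method, and Appendix \ref{appendixa} collects some auxiliary estimates.

\section{Proof of the bounds for the exponential sums}\label{sec2}

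In this section, we prove Theorem \ref{thm4} and derive the consequences of it that are needed later. Put $\nu=K^2/T$. The trivial bound and van der Corput's second derivative test \cite[Theorem 5.9]{Titchmarsh} show that, under the hypotheses of the theorem,
\begin{equation}\label{sup}
|S_I|\ll LL_0^{-1/2}\qquad(T\le t\le2T).
\end{equation}
For a positive integer $\mu$, define
\[
g_I=\sum_{n,n'\in I}\left(1-\frac{|n-n'|}\mu\right)_{\!+}\left(\frac n{n'}\right)^{it}e((n-n')\alpha).
\]
There are $\mu$ partitions of $\Z$ into intervals $J$ with $\mu$ elements, and $g_I$ is the average of $\sum_J|S_{I\cap J}|^2$ over these partitions. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{vdc}
|S_I|^2\le\frac{3\ell}\mu g_I\qquad\text{if }|I|\le\ell\text{ and }\mu\le\ell .
\end{equation}
For fixed $h\ge1$, the numbers $\log((n+h)/n)$ with $n,n+h\in I$ are at least $h/4K^2$ apart. Parseval's identity in $\alpha$ and the mean value theorem \eqref{MV} therefore give, for every real $T_0$,
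\begin{equation}\label{variance}
\frac1T\int_{T_0}^{T_0+T}\!\!\int_0^1(g_I-|I|)^2\,d\alpha\,dt\ll\sum_{1\le h\le\min(\mu,K)}|I|\left(1+\frac\nu h\right)\ll|I|(\mu+\nu\log2K).
\end{equation}

We first estimate the level sets of a product of two separated sums.

\begin{proposition}\label{level}
Let $\ell\ge L_0$ be an integer. Let $I_1,I_2\subset[K,2K]$ be intervals with at most $\ell$ elements each, which are at least $\ell$ apart and lie in a common interval of length $4\ell$. Then, for $V\ge4$, the proportion of the points $(t,\alpha)\in[T,2T]\times[0,1]$ at which $|S_{I_1}S_{I_2}|\ge V^2\ell$ is
\[
\ll V^{-6}+V^{-4}\nu\ell^{-1}\log2K .
\]
\end{proposition}

\begin{proof}
We may assume that such points exist. Then $V^2\le\ell$, and $V^2\ll\ell/L_0$ by \eqref{sup}. Take $\mu=\lceil12\ell/V^2\rceil$ and $\eta=\mu/\ell$, so that $\mu\le\ell$ and $\eta\asymp V^{-2}$. At each of the points in question, \eqref{vdc} gives $g_{I_1}+g_{I_2}\ge4\ell$, and hence
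\[
G:=g_{I_1}+g_{I_2}-|I_1|-|I_2|\ge2\ell .
\]

We now rescale. Let $n_0$ be the least element of $I_1\cup I_2$, write $n=n_0+\ell x$, and put
\[
q(x)=\frac{n_0^2}{\ell^2}\left(\frac{\ell x}{n_0}-\log\Big(1+\frac{\ell x}{n_0}\Big)\right),\qquad y_1=\ell\Big(\alpha+\frac t{2\pi n_0}\Big),\qquad y_2=-\frac{t\ell^2}{2\pi n_0^2}.
\]
Apart from a unimodular factor independent of $n$, we have $n^{it}e(n\alpha)=e(y_1x+y_2q(x))$. On the convex hull of the relevant values of $x$, we have $0\le q'\le4$ and $q''\ge\frac14$. The functions $|S_{I_j}|$ and $g_{I_j}$ have period $\ell$ in $y_1$. Thus the average over $(t,\alpha)$ becomes the average over a rectangle $\mathcal R$ in the $y$-plane, with sides $\ell$ and $\asymp\ell^2/\nu$. Both sides are $\gg\eta^{-1}$. Let $U\subset\mathcal R$ be the set on which $|S_{I_1}S_{I_2}|\ge V^2\ell$.

The function
\[
\varphi_0(u)=\frac{\sin^2\pi u}{u^2}+\frac{\cos^2\pi u}{(u+\frac12)^2}
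\]
satisfies $\varphi_0(u)\asymp(1+u^2)^{-1}$, and its Fourier transform is supported in $[-1,1]$. Choose a maximal $\eta^{-1}$-separated subset $\mathcal P$ of $U$, and define
\[
\varphi(y)=\varphi_0(y_1)\varphi_0(y_2),\qquad W(y)=\sum_{z\in\mathcal P}\varphi(\eta(y-z)).
\]
Then $W\gg1$ on $U$, the Fourier transform of $W$ is supported in $[-\eta,\eta]^2$, and $\int W\asymp|\mathcal P|\eta^{-2}$. Here and below, unspecified integrals are over $\R^2$. Tile the plane by translates of $\mathcal R$, indexed in the natural way by $(m_1,m_2)\in\Z^2$. On the corresponding translate we have $W\ll(1+m_1^2)^{-1}(1+m_2^2)^{-1}$. Applying \eqref{variance} on each translate, we obtain
\begin{equation}\label{GW}
\int G^2W\ll|\mathcal R|\,\ell(\mu+\nu\log2K).
\end{equation}
The frequencies of $G$ lie in $[-4\eta,4\eta]^2$. Hence $G$ is reproduced by convolution with a Schwartz function dilated to the scale $\eta^{-1}$, and the Cauchy--Schwarz inequality gives
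\[
G(z)^2\ll\eta^2\int G(y)^2\varphi(\eta(y-z))\,dy .
\]
Summing over $z\in\mathcal P$, where $G(z)\ge2\ell$, we find that $\ell^2\int W\ll\int G^2W$. Consequently,
\begin{equation}\label{ggW}
\int g_{I_1}g_{I_2}W\le\int(|G|+2\ell)^2W\ll\int G^2W .
\end{equation}

Finally, take two partitions of $\Z$ into intervals with $\mu$ elements, and write $S_{I_1}S_{I_2}$ as the sum of the products $S_{I_1\cap J_1}S_{I_2\cap J_2}$. Two such products are orthogonal in $L^2(W\,dy)$ unless they contain terms for which
\[
|x_1+x_2-x_1'-x_2'|\le\eta,\qquad|q(x_1)+q(x_2)-q(x_1')-q(x_2')|\le\eta .
\]
The values of $q'$ on the two rescaled intervals differ by at least $\frac14$. By the mean value theorem, these inequalities therefore imply that $x_1-x_1'$ and $x_2-x_2'$ are $O(\eta)$. Thus each product is orthogonal to all but $O(1)$ of the others, and
\[
\int|S_{I_1}S_{I_2}|^2W\ll\int\sum_{J_1}|S_{I_1\cap J_1}|^2\sum_{J_2}|S_{I_2\cap J_2}|^2\,W .
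\]
Averaging independently over the two partitions turns the right-hand side into $\int g_{I_1}g_{I_2}W$. The left-hand side is $\gg V^4\ell^2|U|$. The proposition now follows from \eqref{GW} and \eqref{ggW}.
\end{proof}

We turn to Theorem \ref{thm4}. Only values of $V$ with $V^2\ll\ell/L_0$ and $V\ll K$ occur in Proposition \ref{level}. Summing over dyadic $V$, we obtain
\begin{equation}\label{bilinear}
\E|S_{I_1}S_{I_2}|^{p/2}\ll\ell^{p/2}\left(1+(L_0/\ell)^{3-p/2}\log2K\right).
\end{equation}
Let $\ell_0$ and $\ell_1$ be the least powers of $2$ with $\ell_0\ge L_0$ and $\ell_1\ge L$. Place $I$ in an interval with $\ell_1$ elements, and bisect this repeatedly down to intervals with $\ell_0$ elements. Then $S_I^2$ is the sum of the products $S_{I\cap J}S_{I\cap J'}$ over pairs of two kinds. In a pair of the first kind, $J$ and $J'$ have the same size $\ell\ge\ell_0$ and are not adjacent, but their parents are adjacent. In a pair of the second kind, they have size $\ell_0$ and are equal or adjacent. Products of the first kind satisfy \eqref{bilinear}, and those of the second kind are $O(L_0)$ by \eqref{sup}.

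For each $\ell$ there are $O(L/\ell)$ pairs. The $\alpha$-frequencies of a product lie in $J+J'$, and the doubles of these intervals have bounded overlap. Proposition \ref{orth}, with $r=p/2$, therefore gives
\[
\|S_I^2\|_{p/2}\ll\sum_{\ell}\left(\frac L\ell\right)^{1-2/p}\ell\left(1+(L_0/\ell)^{3-p/2}\log2K\right)^{2/p},
\]
where $\ell$ runs over the powers of $2$ in $[\ell_0,\ell_1]$. Since $p>4$, this sum is bounded by a constant multiple of its last term. This proves Theorem \ref{thm4}.

By partial summation, the theorem also holds with $K^{1/2}X_I$ in place of $S_I$. Next, every initial segment of $I$ is the union of at most one of the above intervals of each size $\ell\ge\ell_0$, and an interval with fewer than $\ell_0$ elements. The largest of the sums over the intervals of size $\ell$ has $L^6$ norm $\ll(L/\ell)^{1/6}\ell^{1/2}(\log2K)^{1/6}$. Summing over $\ell$, and using \eqref{sup} and partial summation, we obtain the maximal estimate
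\begin{equation}\label{maximal}
\Big\|\max_{I\subset[K,2K]}|X_I|\Big\|_6\ll(\log2K)^{1/6}\qquad(1\le K\le T).
\end{equation}

We end this section by showing that the average of $|X_I|^2$ over a fairly short range of $\alpha$ is almost constant. Fix a smooth even function $\beta\colon\R\to[0,1]$ which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $(-1,1)$. Let $\Pi_H$ be the operator that multiplies the $h$th Fourier coefficient in $\alpha$ by $\beta(h/H)$.

\begin{proposition}\label{low}
Let $\Lambda\ge2$ be a power of $2$, and let $I=(2^u,2^v]$, where $u<v$ are integers with $2^u\ge\Lambda^2$ and $2^v\le T/\Lambda$. If $H=2^u/\Lambda$, then
\[
\Big\|\Pi_H|X_I|^2-\sum_{n\in I}\frac1n\Big\|_3\ll\Lambda^{-1/3}v^{7/3}.
\]
\end{proposition}

\begin{proof}
Divide each dyadic block $(K,2K]$ of $I$ into $\Lambda$ intervals $J$ with $K/\Lambda$ elements. Let $\omega(x)=x^{-2}\sin^3x$. This is an entire function of exponential type $3$, with $\omega\gg1$ on $[1,2]$ and $|\omega(x)|\le\min(|x|,x^{-2})$ on $\R$. On each range $T'\le|t|\le2T'$, with $T'/T$ an integral power of $2$, we apply Theorem \ref{thm4} with $L=(K/\Lambda)\max(1,T/T')$. This is permissible because $\Lambda\le K\le T/\Lambda$. Summing over $T'$, we get
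\begin{equation}\label{weighted}
\frac1T\int_{\R}\int_0^1|\omega(t/T)|^3|X_J|^6\,d\alpha\,dt\ll\Lambda^{-3}v .
\end{equation}

For $D=2,4,\ldots,H$, let $\Pi_D^\pm$ be the operator with multiplier $\beta(h/D)-\beta(2h/D)$ for $\pm h>0$ and $0$ otherwise. These operators are uniformly bounded on $L^3$. Since $K/\Lambda\ge H$,
\[
\Pi_H|X_I|^2-\sum_{n\in I}\frac1n=\sum_{\pm}\sum_D\sum_{J,J'}\Pi_D^\pm(X_J\overline{X_{J'}}),
\]
where $J$ and $J'$ are equal or adjacent. Fix $D$, the block $(K,2K]$ containing $J$, and the sign, say $+$. Let $n_J$ be the largest element of $J$. A term $e^{i\tau t}e(h\alpha)$ of $\Pi_D^+(X_J\overline{X_{J'}})$ has $h=n-n'$ and $\tau=\log(n/n')=h/x$, with $x$ between $n'$ and $n$. Multiplication by $\omega(t/T)$ changes $\tau$ by at most $3/T\le3/K\Lambda$. Thus the spectrum of $\omega(t/T)\Pi_D^+(X_J\overline{X_{J'}})$ lies in the parallelogram
\[
\frac D4\le h\le D,\qquad\Big|\tau-\frac h{n_J}\Big|\le\frac{CD}{K\Lambda},
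\]
with an absolute constant $C$. On its dilate by $\frac43$ we have $h\ge D/8$, and so $\tau/h=1/n_J+O(1/K\Lambda)$. The numbers $1/n_J$ are at least $1/4K\Lambda$ apart, and hence the dilates have bounded overlap. By Proposition \ref{orth}, \eqref{weighted} and the Cauchy--Schwarz inequality, the sum over these $O(\Lambda)$ pairs $J,J'$ has $L^3$ norm $\ll\Lambda^{2/3}\Lambda^{-1}v^{1/3}$. There are $O(v^2)$ choices of $D$, $K$ and the sign, and the proposition follows.
\end{proof}

\section{Proof of the mean value estimate}\label{sec3}

In this section, we prove Theorem \ref{thm3}. Put $p=2k$ and $Y=T/A$, so that $Y\le T$ and $\LL=\log Y$. Proposition \ref{fourier} and \eqref{maximal} show that, with $\alpha=-a$ and $A\le a\le A+1$,
\begin{equation}\label{afe}
\Big\|\left|\zeta\left(\tfrac12+it,a\right)\right|-|X_{[1,Y]}|\Big\|_6\ll\LL^{1/6}.
\end{equation}
Together with \eqref{maximal}, this proves the theorem for bounded $\LL$. We therefore assume that $\LL$ is sufficiently large.

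Let $\Lambda=2^m$ be the least power of $2$ with $\Lambda\ge\LL^{132}$ and, if $p<6$, with $\Lambda^{3-p/2}\ge\LL$. Thus $m\asymp\log\LL$. If $\Lambda^2\le K\le Y/\Lambda$, then $L_0/K\le1/\Lambda$, and Theorem \ref{thm4} gives
\begin{equation}\label{block}
\E|X_{(K,2K]}|^p\ll\begin{cases}1&\text{if }p<6,\\ \LL&\text{if }p=6.\end{cases}
\end{equation}
We begin with sums of well-separated blocks.

\begin{proposition}\label{separated}
Let $v_0=0$, and let $u_j,v_j$, for $1\le j\le J$, be integers such that
\[
v_{j-1}+2m\le u_j<v_j\le u_j+b,\qquad2^{v_J}\le Y/\Lambda .
\]
Put $I_j=(2^{u_j},2^{v_j}]$ and
\[
\xi_j=\LL^{-1/2}X_{I_j},\qquad\sigma_j^2=\LL^{-1}\sum_{n\in I_j}\frac1n,\qquad\sigma^2=\sum_{j=1}^J\sigma_j^2 .
\]
Then, for $\LL^{-3/5}\le\varepsilon\le1$,
\[
\int_0^1\left(\left|\E_t|\xi_1+\cdots+\xi_J|^p-\Gamma(k+1)\sigma^p\right|-\varepsilon\right)_+d\alpha\ll\Big(\frac{b\log\LL}\varepsilon\Big)^6\LL^{-\kappa}.
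\]
\end{proposition}

\begin{proof}
Note that $J\le\LL$ and $\sigma\le1$. Let $\gamma_j$ be independent standard complex Gaussian variables scaled to have variances $\sigma_j^2$, and let $\Phi_j(z)$ be the expectation of $|z+\gamma_{j+1}+\cdots+\gamma_J|^p$. Then $\Phi_J(z)=|z|^p$ and $\Phi_0(0)=\Gamma(k+1)\sigma^p$. Also $\Phi_j(z)\ge|z|^p$ by convexity, and the derivatives of $\Phi_j$ of order $i\le3$ are $O((1+|z|)^{p-i})$. Define
\[
Z_j=\xi_1+\cdots+\xi_j,\qquad F_j(\alpha)=\E_t\Phi_j(Z_j)-\Phi_0(0).
\]
We have $F_0=0$, and we must estimate $\E(|F_J|-\varepsilon)_+$. Put
\[
\lambda=2\varepsilon^{-1}\log\LL,\qquad\delta=\lambda^{-2},
\]
so that $\lambda$ is large and $\lambda\le\LL$.

Fix $j$, and abbreviate
\[
Z=Z_{j-1},\quad\xi=\xi_j,\quad F=F_{j-1},\quad\rho=(1+|Z|^2)^{1/2},\quad H=2^{u_j}/\Lambda .
\]
A prime denotes differentiation with respect to $\alpha$ when applied to $Z$, $F$ or $f$ below. As a trigonometric polynomial in $\alpha$, $Z$ has degree at most $H/\Lambda$. By \eqref{maximal}, the triangle inequality and Bernstein's inequality,
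\begin{equation}\label{crude}
\|\rho\|_6+\|\xi\|_6\ll\LL,\qquad\|Z'\|_6\ll\LL H/\Lambda .
\end{equation}
Since $\Phi_{j-1}(z)\ge|z|^p$, we also have, for every $\alpha$,
\begin{equation}\label{rhoF}
\E_t\rho^p\ll1+|F| .
\end{equation}

\emph{The quadratic terms.} Let $\Psi$ be a $C^1$ function on $\mathbb C$ with $\Psi(z)\ll(1+|z|)^{p-2}$ and $\nabla\Psi(z)\ll(1+|z|)^{p-3}$. Let $\theta$ be a real function which is constant on $(-\infty,-2]$ and on $[2,\infty)$, and whose supremum norm and Lipschitz constant are at most $\vartheta$. We claim that
\begin{equation}\label{quadratic}
\E\big[\theta(F)\Psi(Z)g\big]\ll\vartheta\LL^6\Lambda^{-1/3}\qquad\text{for }g=\xi^2\text{ and }g=|\xi|^2-\sigma_j^2 .
\end{equation}
Put $f=\theta(F)\Psi(Z)$, $r=p/2$ and $r'=p/(p-2)$. By \eqref{crude}, $\|f\|_{r'}\ll\vartheta\LL^4$ and $\|g\|_r\ll\LL^2$. The part of $f'$ that comes from differentiating $\Psi(Z)$ has $L^{r'}$ norm $\ll\vartheta\|\rho\|_p^{p-3}\|Z'\|_p$. The other part vanishes unless $|F|\le2$. For such $\alpha$, \eqref{rhoF} and H\"older's inequality give
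\[
\E_t|\Psi(Z)|^{r'}\ll1,\qquad|F'|\ll\E_t[\rho^{p-1}|Z'|]\ll(\E_t|Z'|^p)^{1/p},
\]
so this part has $L^{r'}$ norm $\ll\vartheta\|Z'\|_p$. Altogether $\|f'\|_{r'}\ll\vartheta\LL^4H/\Lambda$, and Proposition \ref{parts} gives
\[
\E[f(g-\Pi_Hg)]\ll\vartheta\LL^6/\Lambda .
\]
Moreover, $\Pi_H\xi^2=0$, and $\|\Pi_H(|\xi|^2-\sigma_j^2)\|_r\ll\LL^2\Lambda^{-1/3}$ by Proposition \ref{low}. This proves \eqref{quadratic}.

\emph{The linear term.} Write $\partial=\partial/\partial z$. We claim that
\begin{equation}\label{linear}
\E\big|\E_t[\partial\Phi_j(Z)\xi]\big|\ll\LL^6\Lambda^{-1/12}.
\end{equation}
Let $B=\Lambda^{1/12}$ and $\psi(z)=\beta(|z|/B)$. The function $\Psi_0=\psi\,\partial\Phi_j$ and its gradient are $O(B^5)$. Choose a unimodular function $c(\alpha)$ such that
\[
\E\big|\E_t[\Psi_0(Z)\xi]\big|=\E[\Psi_0(Z)c\xi].
\]
By Parseval's identity and \eqref{MV},
\[
\|\Pi_H(c\xi)\|_2^2\ll\sum_{|h|\le H}\sum_{n\in I_j}\frac{|\widehat c(h-n)|^2}n\ll\frac H{2^{u_j}}=\frac1\Lambda .
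\]
Treating $c\xi-\Pi_H(c\xi)$ by Proposition \ref{parts} and \eqref{crude}, we obtain
\[
\E[\Psi_0(Z)c\xi]\ll B^5\Lambda^{-1/2}+B^5\LL^2\Lambda^{-1}\ll\LL^2\Lambda^{-1/12}.
\]
For the remaining part of \eqref{linear}, we use the Cauchy--Schwarz inequality and then \eqref{quadratic} with $\theta=1$. Since $\rho\ge B/2$ wherever $\psi(Z)\neq1$, this gives
\begin{align*}
\E\big[(1-\psi(Z))\rho^{p-1}|\xi|\big]&\le(\E\rho^p)^{1/2}\big(\E[(1-\psi(Z))\rho^{p-2}|\xi|^2]\big)^{1/2}\\
&\ll\LL^3\big(\LL^6B^{-2}+\LL^6\Lambda^{-1/3}\big)^{1/2}.
\end{align*}
This proves \eqref{linear}.

\emph{The increments.} The number $\Phi_{j-1}(z)$ is the expectation of $\Phi_j(z+\gamma_j)$. Expanding $\Phi_j(Z+\xi)$ and $\Phi_j(Z+\gamma_j)$ to second order, we can write $F_j-F=d_1+d_2+d_3$, where
\begin{gather*}
d_1=2\Re\,\E_t[\partial\Phi_j(Z)\xi],\qquad d_2=\Re\,\E_t[\partial^2\Phi_j(Z)\xi^2]+\E_t[\partial\bar\partial\Phi_j(Z)(|\xi|^2-\sigma_j^2)],\\
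d_3\ll\E_t\big[(|\xi|^3+\sigma_j^3)\rho^{p-3}+|\xi|^p+\sigma_j^p\big].
\end{gather*}
Introduce the functions of $\alpha$
\[
Q=\E_t[(|\xi|^2+\sigma_j^2)\rho^{p-2}],\qquad w_j=\E_t|\xi|^p+\sigma_j^p .
\]
For $x\ge0$ we have $x^3\rho^{p-3}\le\delta x^2\rho^{p-2}+\delta^{-3}x^p$ and $x^2\rho^{p-2}\le\delta\rho^p+\delta^{-2}x^p$. With \eqref{rhoF}, these inequalities yield
\begin{equation}\label{dbounds}
d_2\ll Q,\qquad d_3\ll\delta Q+\delta^{-3}w_j,\qquad Q\ll\delta(1+|F|)+\delta^{-2}w_j .
\end{equation}

\emph{The test function.} Let $\Theta(x)=e^{-\lambda\varepsilon}\cosh\lambda x$ for $|x|\le\varepsilon$, extended linearly on either side as a $C^1$ function. Put $\Xi=\min(\Theta,1)$. One checks directly that
\begin{gather*}
\Theta(0)=\LL^{-2},\qquad\Theta(x)\ge\tfrac\lambda3(|x|-\varepsilon)_+,\qquad(1+|x|)\,\Xi(x)\ll\Theta(x),\\
|\Theta'|\le\lambda\Xi,\qquad0\le\Theta''\le\lambda^2\Xi,\qquad\Xi(x+u)\ll\Xi(x)\quad\text{for }|u|\le1/\lambda .
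\end{gather*}
Both $\Theta'$ and $\Xi$ are admissible choices of $\theta$ in \eqref{quadratic}, with $\vartheta=\lambda^2$.

Let $d=d_2+d_3$. We claim that, for every $\alpha$,
\begin{equation}\label{second}
\Theta(F+d)-\Theta(F)-\Theta'(F)d\ll\Xi(F)Q+\lambda^7w_j .
\end{equation}
If $w_j>\delta^4(1+|F|)$, then $d\ll\delta^{-3}w_j$ by \eqref{dbounds}, and the left-hand side is at most $2\lambda|d|\ll\lambda^7w_j$. Otherwise, $d\ll\delta(1+|F|)$. If in addition $|F|>2$, then $\Theta$ is linear between $F$ and $F+d$, and the left-hand side vanishes. If $|F|\le2$, then $d\ll\lambda^{-2}$, and the left-hand side is
\[
\ll\lambda^2\Xi(F)d^2\ll\Xi(F)|d|\ll\Xi(F)Q+\lambda^6w_j .
\]
This proves \eqref{second}. By \eqref{dbounds}, the term $\Theta'(F)d_3$ obeys the same bound. As $|\Theta'|\le\lambda$, we conclude that
\[
\Theta(F_j)=\Theta(F)+\Theta'(F)d_2+O\big(\lambda|d_1|+\Xi(F)Q+\lambda^7w_j\big).
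\]

We integrate this relation over $\alpha$. Since $\lambda\le\LL$ and $\Lambda\ge\LL^{132}$, the estimates \eqref{quadratic} and \eqref{linear} show that $\E[\Theta'(F)d_2]$ and $\lambda\E|d_1|$ are $O(\LL^{-3})$. Also, by \eqref{quadratic} and \eqref{rhoF},
\[
\E[\Xi(F)Q]=2\sigma_j^2\,\E[\Xi(F)\rho^{p-2}]+O(\LL^{-3})\ll\sigma_j^2\,\E\Theta(F)+\LL^{-3}.
\]
Therefore
\[
\E\Theta(F_j)\le(1+O(\sigma_j^2))\,\E\Theta(F_{j-1})+O(\lambda^7\E w_j+\LL^{-3}).
\]
By \eqref{block} and the triangle inequality,
\begin{equation}\label{jumps}
\sum_{j=1}^J\E w_j\ll b^6\LL^{-\kappa}.
\end{equation}
Since $\sum_j\sigma_j^2\le1$ and $\kappa\le2$, iteration gives $\E\Theta(F_J)\ll\lambda^7b^6\LL^{-\kappa}$. Hence $\E(|F_J|-\varepsilon)_+\ll\lambda^6b^6\LL^{-\kappa}$, as required.
\end{proof}

We can now complete the proof of Theorem \ref{thm3}. Suppose that $\LL^{-1/10}\le\varepsilon\le1$, and put $b=\lceil2m\varepsilon^{-2}\rceil$. Let $v$ be the largest integer with $2^v\le Y/\Lambda$. Cut $(2m,v]$ into consecutive segments whose lengths are alternately $b$ and $2m$, the last one being possibly shorter. The odd-numbered and the even-numbered segments give two families of blocks to which Proposition \ref{separated} applies. Denote the corresponding normalised sums by $Z$ and $\tilde Z$. Their variances satisfy $\sigma^2=1+O(\varepsilon^2)$ and $\tilde\sigma^2\ll\varepsilon^2$.

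The integers $n\le Y$ that belong to neither family lie in $O(m)$ dyadic blocks. Thus, by \eqref{afe} and \eqref{maximal},
\[
\LL^{-1/2}\left|\zeta\left(\tfrac12+it,a\right)\right|=|Z+\tilde Z|+Z^*,\qquad\E|Z^*|^p\ll(m\LL^{-1/3})^p\ll m^6\LL^{-\kappa}.
\]
Put
\[
F=\E_t|Z|^p-\Gamma(k+1)\sigma^p,\qquad\tilde F=\E_t|\tilde Z|^p-\Gamma(k+1)\tilde\sigma^p .
\]
The inequality $||x+y|^p-|x|^p|\ll\varepsilon|x|^p+\varepsilon^{1-p}|y|^p$ shows that, for every $a$,
\[
\LL^{-k}\,\E_t\left|\zeta\left(\tfrac12+it,a\right)\right|^p-\Gamma(k+1)\ll\varepsilon+\varepsilon^{-5}\big((|F|-\varepsilon^6)_++(|\tilde F|-\varepsilon^6)_++\E_t|Z^*|^p\big).
\]
By Proposition \ref{separated}, with $\varepsilon^6$ in place of $\varepsilon$, the integral over $a$ of the last term is $O(\varepsilon^{-53}(\log\LL)^{12}\LL^{-\kappa})$. Replacing $\varepsilon$ by a small constant multiple of it, we obtain the theorem whenever $\varepsilon$ exceeds a suitable constant multiple of $\LL^{-1/10}$. For smaller $\varepsilon$, the asserted bound is $\gg1$ and follows from the case $\varepsilon=1$.

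\section{Proof of the asymptotic formulae}\label{sec4}

In this section, we deduce Theorems \ref{thm1} and \ref{thm2}. By the recurrence $\zeta(s,a)=a^{-s}+\zeta(s,a+1)$ and Minkowski's inequality, the assertions with $2<k\le3$ are unaffected by an integer shift of $a$. It is therefore enough to prove them for almost every $a\in[1,2]$.

For $2<k\le3$, large $T$ and $(\log T)^{-1/2}\le\varepsilon\le1$, we have
\begin{equation}\label{global}
\int_1^2\left(\left|\frac{M_k(T,a)}{T(\log T)^k}-\Gamma(k+1)\right|-\varepsilon\right)_{\!+}da\ll\frac{(\log\log T)^{12}}{\varepsilon^{60}(\log T)^\kappa}.
\end{equation}
To see this, apply Theorem \ref{thm3}, with $A=1$ and $\varepsilon/2$, on the ranges $[2^{-i}T,2^{1-i}T]$ with $2\le2^i\le T^{1/2}$. The normalised means over these ranges enter with the weights $2^{-i}(\log(2^{-i}T)/\log T)^k$, whose sum is $1-O(1/\log T)$. The remaining range lies in $[0,2T^{1/2}]$, and it contributes $O(T^{-1/2})$ by the case $\varepsilon=1$ of the same theorem.

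Suppose first that $2<k<3$. For fixed $\varepsilon$ and a fixed positive integer $r$, the right-hand side of \eqref{global} is summable along $T=e^{n/r}$, because $\kappa>1$. Hence \eqref{HSconj} holds along each of these sequences for almost every $a$. As $M_k(T,a)$ increases with $T$ and $r$ is arbitrary, it holds for unrestricted $T$. Thus, for almost every $a>0$, the formula \eqref{HSconj} is true for all rational $k\in(2,3)$.

Fix such an $a$, and let $P_T$ be the distribution of $|\zeta(\frac12+it,a)|^2/\log T$, with $t$ uniform in $[0,T]$. As $T\to\infty$, these measures are tight, and $x^k$ is uniformly integrable with respect to them for every $0<k<3$. Any weak limit $P$ therefore satisfies $\int x^k\,dP=\Gamma(k+1)$ for rational $k\in(2,3)$. By analytic continuation, this identity holds throughout the strip $2<\Re(k)<3$. Uniqueness of the Mellin transform shows that $P$ agrees with $e^{-x}dx$ on $(0,\infty)$, and then on $[0,\infty)$ because both are probability measures. Theorem \ref{thm1} follows. The lower bound in Theorem \ref{thm2}(ii) follows as well, by Fatou's lemma.

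Now let $k=3$. The estimate \eqref{L1} follows from \eqref{global} with $\varepsilon=(\log T)^{-1/61}$. Next, take $\varepsilon(T)=(\log\log T)^{-1/60}$, and denote the resulting integrand in \eqref{global} by $\Delta(T,a)$. Then
\[
\int_1^2\Delta(T,a)\,da\ll\frac{(\log\log T)^{13}}{\log T}.
\]
Consequently, if $T_0$ is a large constant, the quantities
\[
\int_{T_0}^\infty\frac{\Delta(T,a)}{\varepsilon(T)(\log\log T)^{15}}\frac{dT}T\qquad\text{and}\qquad\sum_{2^n\ge T_0}\frac{\Delta(2^n,a)}{(\log n)^{15}}
\]
are integrable in $a$, and hence finite for almost every $a$. The finiteness of the second gives the upper bound in (ii), by monotonicity. The finiteness of the first gives
\begin{equation}\label{exceptional}
\int_{T_0}^X\frac{\Delta(T,a)}{\varepsilon(T)}\frac{dT}T\ll_a(\log\log X)^{15},
\end{equation}
which proves (i) with $\mathcal E_a=\{T\ge T_0:\Delta(T,a)>\varepsilon(T)\}$. Finally, integration by parts, (ii) and \eqref{exceptional} yield
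\begin{align*}
\int_1^X\left|\zeta\left(\tfrac12+it,a\right)\right|^6\frac{dt}t&=\frac{M_3(X,a)}X+\int_{T_0}^X\frac{M_3(T,a)}{T^2}\,dT+O_a(1)\\
&=\left(\tfrac32+o(1)\right)(\log X)^4+O_a\big((\log X)^3(\log\log X)^{15}\big),
\end{align*}
which is (iii).

\section{Application to related functions}\label{sec5}

We first return to the asymptotic expansion \eqref{expansion}. For $s=\frac12+it$ and $t\ge a\ge1$, the bounds of \cite[Theorem 1.2]{Nemes} give $a^{1/2}|R_1(s,a)|\ll t^2a^{-3/2}$. The typical size of this remainder is far smaller. In the setting of Theorem \ref{thm3}, the first two terms on the right-hand side of \eqref{expansion} are $O(1)$. Taking $\varepsilon=\LL^{-1/61}$ in that theorem, we therefore obtain
\[
\int_A^{A+1}\left|\frac1T\int_T^{2T}\left|a^{1/2}R_1\left(\tfrac12+it,a\right)\right|^6dt-6\Big(\log\frac TA\Big)^3\right|da\ll\Big(\log\frac TA\Big)^{3-\frac1{62}},
\]
uniformly for $1\le A\le T/16$. Thus, beyond the range in which \eqref{expansion} is asymptotic, the mean size of $R_1(\frac12+it,a)$ is $(a^{-1}\log(t/a))^{1/2}$.

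The polylogarithm on the unit circle is related to the Hurwitz zeta function by the formula
\[
\operatorname{Li}_s(e^{2\pi ia})=\frac{\Gamma(1-s)}{(2\pi)^{1-s}}\left(e^{\frac\pi2i(1-s)}\zeta(1-s,a)+e^{-\frac\pi2i(1-s)}\zeta(1-s,1-a)\right),
\]
valid for $0<a<1$ (see \cite[\S25.13]{NIST}). It follows that, for $t\ge1$,
\[
\left|\operatorname{Li}_{\frac12+it}(e^{2\pi ia})\right|=\left|\zeta\left(\tfrac12+it,a\right)\right|+O_a(e^{-t}).
\]
Hence Theorem \ref{thm1} and parts (i)--(iii) of Theorem \ref{thm2} hold, for almost every $a\in(0,1)$, with $\operatorname{Li}_{\frac12+it}(e^{2\pi ia})$ in place of $\zeta(\frac12+it,a)$.

\section{Discussion}\label{sec6}

We conclude by discussing how far the results are from the full conjecture.

First, consider the exceptional set in Theorem \ref{thm2}. It is caused by the value $\kappa=1$, for which the bound \eqref{global} just fails to be summable along a geometric sequence. This value enters only through \eqref{jumps}. There are about $\log T$ dyadic blocks, each has sixth moment $O(\log T)$, and the normalising factor is $(\log T)^{-3}$. If the bound $\LL$ in \eqref{block} could be replaced by $\LL^{1-c}$ for some $c>0$, our proof would give \eqref{HSconj} for $k=3$, for almost every $a$ and unrestricted $T$.

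We expect such an improvement to be true, but it requires a new idea. The proof of Theorem \ref{thm4} uses the logarithm only through its curvature and the spacing of its differences. For quadratic Weyl sums, which share these features, a logarithmic loss in the sixth moment is known to be necessary \cite{Bourgain}. For the same reason, the method says nothing about \eqref{HSconj} for $k>3$.

Second, the theorems do not identify any particular admissible value of $a$. Some values must be excluded, since for rational $a$ the fourth moment already has order $T(\log T)^4$ \cite{Sahay}.

Finally, the numerical exponents $12$, $15$, $60$ and $\frac1{62}$ have not been optimised.

\appendix

\section{Auxiliary estimates}\label{appendixa}

We have repeatedly used the following mean value theorem (see \cite{MV}). If the real numbers $\tau_n$ are at least $\delta$ apart, then, for every real $T_0$,
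\begin{equation}\label{MV}
\int_{T_0}^{T_0+T}\Big|\sum_nc_ne^{i\tau_nt}\Big|^2dt\ll\Big(T+\frac1\delta\Big)\sum_n|c_n|^2 .
\end{equation}

In the next two propositions, $r'$ is the exponent conjugate to $r$. The first is a form of \cite[Lemma 6.1]{TVV}.

\begin{proposition}\label{orth}
Let $2\le r<\infty$, and let $f_i$ be finitely many functions in $L^r(\R\times\R/\Z)$. Suppose that the spectrum of $f_i$ lies in a parallelogram $P_i$, and that the dilates of the $P_i$ by $\frac43$ about their centres have bounded overlap. Then
\[
\Big\|\sum_if_i\Big\|_{L^r}\ll\Big(\sum_i\|f_i\|_{L^r}^{r'}\Big)^{1/r'}.
\]
The same holds on $[T,2T]\times\R/\Z$ if each $P_i$ is an interval containing the $\alpha$-frequencies of $f_i$.
\end{proposition}

\begin{proof}
Let $\mathcal M_i$ be the Fourier multiplier operator whose symbol is an affine copy of a fixed smooth bump, equal to $1$ on $P_i$ and supported in its dilate. Its kernel has $L^1$ norm $O(1)$. The map $(f_i)\mapsto\sum_i\mathcal M_if_i$ is therefore bounded from $\ell^1(L^\infty)$ to $L^\infty$. By Plancherel's theorem, it is bounded from $\ell^2(L^2)$ to $L^2$. The result follows by interpolation.
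\end{proof}

\begin{proposition}\label{parts}
Let $1<r<\infty$ and $H\ge1$. If $f$ is periodic and absolutely continuous in $\alpha$, then
\[
\E[f(g-\Pi_Hg)]\ll H^{-1}\|\partial f/\partial\alpha\|_{r'}\|g\|_r .
\]
\end{proposition}

\begin{proof}
The function $(1-\beta(x))/x$ and its derivative are square integrable, so it is the Fourier transform of an integrable function. Hence $g-\Pi_Hg=\partial g_1/\partial\alpha$, where $g_1$ is the convolution in $\alpha$ of $g$ with a kernel of $L^1$ norm $O(1/H)$. It remains to integrate by parts and apply H\"older's inequality.
\end{proof}

The last proposition is an approximate functional equation in $L^6$ with respect to $a$.

\begin{proposition}\label{fourier}
Let $t\ge A\ge1$, $s=\frac12+it$ and $y=t/2\pi A$. Put $\chi(t)=\Gamma(1-s)(2\pi)^{s-1}e^{\frac\pi2i(1-s)}$, so that $|\chi(t)|^2=(1+e^{-2\pi t})^{-1}$. Then
\[
\int_A^{A+1}\Big|\zeta(s,a)-\chi(t)\sum_{1\le n\le y}n^{s-1}e(-na)\Big|^6da\ll1 .
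\]
\end{proposition}

\begin{proof}
By analytic continuation from $\Re(s)>1$, the coefficient of $e(-na)$ in the Fourier series of $\zeta(s,a)$ on $[A,A+1]$ is
\[
b_0=\frac{A^{1-s}}{s-1},\qquad b_n=\int_A^\infty x^{-s}e(nx)\,dx\quad(n\neq0).
\]
For $n\ge1$, the same integral taken over $(0,\infty)$ equals $\chi(t)n^{s-1}$. Let $r_n=b_n-\chi(t)n^{s-1}$ for $1\le n\le y$, and $r_n=b_n$ otherwise.

The ratio of the amplitude of the integrand to the derivative of its phase is $x^{1/2}/(2\pi nx-t)$. We apply the first derivative test \cite[Lemma 4.3]{Titchmarsh}, on $[A,\infty)$ if $n<0$ or $n>y+1$, and on $(0,A]$ if $1\le n<y-1$. In each case the ratio has at most two intervals of monotonicity. This gives $r_n\ll1/|n|$ for $n<0$, and $r_n\ll1/|n-y|$ in the other two cases. For the remaining $n\ge1$, the second derivative test \cite[Lemma 4.5]{Titchmarsh} on dyadic ranges shows that the integral over $(0,A]$ is $O((A/t)^{1/2})$, and so $r_n\ll1$. Also $r_0\ll1$. Thus $\sum_n|r_n|^{6/5}\ll1$, and the proposition follows from the Hausdorff--Young inequality.
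\end{proof}

\begin{thebibliography}{99}

\bibitem{Andersson} J. Andersson, Mean value properties of the Hurwitz zeta-function, \emph{Math. Scand.} \textbf{71} (1992), 295--300.

\bibitem{Bourgain} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I, \emph{Geom. Funct. Anal.} \textbf{3} (1993), 107--156.

\bibitem{FP} A. de Faveri, M. Pandey, The sixth moment of the Riemann zeta function, arXiv:2610.01035.

\bibitem{Freedman} D. A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} \textbf{3} (1975), 100--118.

\bibitem{FGM} Y. Fu, L. Guth, D. Maldague, Sharp superlevel set estimates for small cap decouplings of the parabola, arXiv:2107.13139.

\bibitem{GMW} L. Guth, D. Maldague, H. Wang, Improved decoupling for the parabola, arXiv:2009.07953.

\bibitem{HS} W. Heap, A. Sahay, The fourth moment of the Hurwitz zeta function, arXiv:2405.10888.

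\bibitem{KM} M. Katsurada, K. Matsumoto, Explicit formulas and asymptotic expansions for certain mean square of Hurwitz zeta-functions, I, \emph{Math. Scand.} \textbf{78} (1996), 161--177.

\bibitem{KL} J. F. Koksma, C. G. Lekkerkerker, A mean-value theorem for $\zeta(s,w)$, \emph{Indag. Math.} \textbf{14} (1952), 446--452.

\bibitem{LY} Z. K. Li, P.-L. Yung, An improved high-low method for the parabola, arXiv:2609.33949.

\bibitem{MV} H. L. Montgomery, R. C. Vaughan, Hilbert's inequality, \emph{J. London Math. Soc. (2)} \textbf{8} (1974), 73--82.

\bibitem{Nemes} G. Nemes, Error bounds for the asymptotic expansion of the Hurwitz zeta function, \emph{Proc. R. Soc. A} \textbf{473} (2017), 20170363.

\bibitem{NIST} F. W. J. Olver, D. W. Lozier, R. F. Boisvert, C. W. Clark (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{Rane} V. V. Rane, On the mean square value of Dirichlet $L$-series, \emph{J. London Math. Soc. (2)} \textbf{21} (1980), 203--215.

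\bibitem{Sahay} A. Sahay, Moments of the Hurwitz zeta function on the critical line, arXiv:2103.13542.

\bibitem{SZ} R. Salem, A. Zygmund, On lacunary trigonometric series, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{33} (1947), 333--338.

\bibitem{TVV} T. Tao, A. Vargas, L. Vega, A bilinear approach to the restriction and Kakeya conjectures, \emph{J. Amer. Math. Soc.} \textbf{11} (1998), 967--1000.

\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

\end{thebibliography}

\end{document}
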